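\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\g}{\mathfrak g}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\bD}{\mathbf D}
\newcommand{\bP}{\mathbf P}
\newcommand{\ep}{\varepsilon}
\newcommand{\sg}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\pt}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\vn}[1]{\|#1\|}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Almost sure global well-posedness for Yang-Mills at all subcritical regularities}
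\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Yang-Mills equation on $\R^{3+1}$ in the temporal gauge is almost surely globally well-posed for randomized data of any size in $H^s\times H^{s-1}$, for every $s$ above the scaling exponent $\frac12$.

The rough part of the solution is modeled by a free wave whose angular pieces are rotated by covariantly smoothed Wilson lines of the solution itself. The error of this ansatz is linear in the $L^2$ norm of the curvature of the remainder. One gauge-invariant energy estimate then controls the remainder on any given time interval.

Randomness enters only through an explicit norm of the free wave, so we also obtain a deterministic theorem for periodic fields of infinite energy.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the long time existence of large Yang-Mills fields of infinite energy in three space dimensions. Let $G$ be a compact matrix group and let $\g$ be its Lie algebra, with an invariant inner product. To a $\g$-valued connection $A$ one associates
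\[
\bD_j=\pt_j+[A_j,\cdot\,],\qquad F_{jk}[A]=\pt_jA_k-\pt_kA_j+[A_j,A_k].
\]
In the temporal gauge $A_0=0$ the \emph{Yang-Mills equation} is the system
\begin{equation}\label{YM}\tag{YM}
\pt_tA_i=E_i,\qquad \pt_tE_i=\bD_jF_{ji}[A],
\end{equation}
together with the \emph{constraint}, which the flow preserves,
\begin{equation}\label{Gauss}
\bD_jE_j=0.
\end{equation}
Repeated indices are summed from $1$ to $3$. A $G$-valued map $h$ acts by $h\cdot A=hAh^{-1}-\nabla h\,h^{-1}$ and $E\mapsto hEh^{-1}$.

Write $\cH^s=H^s\times H^{s-1}$. The conserved energy lies at the level of $\cH^1$, and the scaling $A\mapsto\lambda A(\lambda t,\lambda x)$ lies at the level of $\cH^{1/2}$. The basic question is whether large solutions are global in the whole range between the two.

\subsection{Earlier results}
Smooth data have global smooth solutions. This is due to Eardley and Moncrief \cite{EM} on $\R^3$, and the case of $\T^3$ is contained in \cite{CS}. Klainerman and Machedon \cite{KM95} treated data of finite energy; see also \cite{Oh}. Local well-posedness in $\cH^s$ for $s>\frac34$ was proved by Tao \cite{Tao03} for small data and by Oh and Tataru \cite{OT} in general. Large global solutions below the energy were obtained by Gavrus, who built a modified energy from the Yang-Mills heat flow.

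\begin{theorem}[\cite{Ga}]
The equation \eqref{YM} is globally well-posed in $\cH^s(\R^3)$ for $s>\frac56$.
\end{theorem}

For Maxwell-Klein-Gordon the local theory reaches $s>\frac12$ \cite{MS}, while the global results of \cite{KRT} and \cite{Ga} require $s>\frac{\sqrt3}2$ and $s>\frac56$.

For random data, Burq and Tzvetkov \cite{BT14} constructed large global solutions of the cubic wave equation. For gauge fields the closest work is that of Krieger, L\"uhrmann and Staffilani \cite{KLS}. They obtained global solutions of Maxwell-Klein-Gordon on $\R^{4+1}$ from small random data slightly below the critical regularity.

\subsection{Main results}
Let $\frac12<s<1$. Let $u^{(j)}=(u^{(j)}_0,u^{(j)}_1)$ be pairs of divergence-free $\g$-valued vector fields on $\R^3$ with
\[
\operatorname{supp}\widehat{u^{(j)}}\subset B(m_j,2)\cup B(-m_j,2),\qquad |m_j|\to\infty,\qquad \sum_j\vn{u^{(j)}}_{\cH^s}^2<\infty .
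\]
Let $\gamma_j$ be independent, real, centered random variables with $\sup_j\mathbb E|\gamma_j|^q<\infty$ for all $q$. Put
\[
u=\sum_j\gamma_ju^{(j)},\qquad u^n=\sum_{|m_j|\le2^n}\gamma_ju^{(j)}.
\]
This includes the Wiener randomization of an arbitrary divergence-free pair in $\cH^s$. For Gaussian or Bernoulli $\gamma_j$ the randomization gains no Sobolev regularity, cf.\ \cite[Appendix B]{BT08}.

We add an arbitrary pair $v=(v_0,v_1)\in\cH^1$ and enforce the constraint:
\begin{equation}\label{data}
\bar A=u_0+v_0,\qquad \bar E=u_1+v_1+\bD\xi ,
\end{equation}
where $\xi\in\dot H^1$ is the unique function for which \eqref{Gauss} holds. We will see that $\xi$ exists almost surely. Every pair in $u+\cH^1$ which satisfies \eqref{Gauss} has this form, with $\xi=0$.

\begin{theorem}\label{Main}
Let $\frac12<s<1$. Almost surely, the following holds for all $v\in\cH^1(\R^3)$. Let $v^n\in H^\infty\times H^\infty$ converge to $v$ in $\cH^1$, and let $(A^n,E^n)$ be the global smooth solution of \eqref{YM} whose data are obtained from $u^n,v^n$ by \eqref{data}. Then $(A^n,E^n)$ converges in
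\[
C([-T,T];\cH^\sg_{loc}(\R^3))\qquad\text{for all }T<\infty,\ \sg<s .
\]
The limit is a global solution of \eqref{YM}, \eqref{Gauss} with data $(\bar A,\bar E)$. It does not depend on the sequence $v^n$, and it depends continuously on $v$.
\end{theorem}

No smallness or symmetry is assumed. This answers the question above for almost every datum. We do not prove global existence for \emph{every} datum in $\cH^s$, and uniqueness is meant in the sense stated, as uniqueness of the limit of smooth solutions.

Theorem \ref{Main} follows from a deterministic result on $\T^3=(\R/2\pi\mathbb Z)^3$. A divergence-free solution of $\Box\phi=0$ with mean zero can be written uniquely as
\[
\phi=\operatorname{Re}\varphi,\qquad \varphi=\sum_{k\ne0}c_ke^{i(k\cdot x-|k|t)},\qquad k\cdot c_k=0 .
\]
Let $\mathcal K_l$, $l\ge0$, be the nested partitions of $\mathbb S^2$ into $6\cdot4^l$ caps obtained by projecting the dyadic squares on the faces of a cube. Let $\om_\ka$ be the center of $\ka$. The letters $M,N$ always denote powers of $4$. Let $\varphi_{N,\ka}$ be the part of the sum with $N\le|k|<4N$ and $k/|k|\in\ka$, and let $\phi_{N,\ka}=\operatorname{Re}\varphi_{N,\ka}$.

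\begin{definition}
With $\phi[0]=(\phi,\pt_t\phi)(0)$, set
\begin{gather*}
\vn{\phi}_{\mathcal Y^s_T}=\sup_{N}\ \sup_{2^l\le N^{1/2}}\ \sup_{|t|\le T}\ N^s\Big(\sum_{\ka\in\mathcal K_l}\vn{\varphi_{N,\ka}(t)}_{L^\infty}^2\Big)^{1/2},\\
\vn{(A,E)}_{\mathcal X^s_T}=\inf\big\{\vn{\phi}_{\mathcal Y^s_T}+\vn{v}_{\cH^1}:\ (A,E)=\phi[0]+v\big\}.
\end{gather*}
\end{definition}

For instance, $\vn{\phi}_{\mathcal Y^s_T}\le\sum|k|^s|c_k|$. We call $A$ \emph{irreducible} on a domain if the only $H^1$ solutions of $\bD\xi=0$ there are the constants in the center of $\g$.

\begin{theorem}\label{Torus}
Let $\frac12<\sg<s<1$ and $T,K>0$. Let $\Sigma_K$ be the set of smooth data on $\T^3$ which satisfy \eqref{Gauss} and have $\mathcal X^s_T$ norm less than $K$, with the distance of $\cH^{1/2}$. The solution map
\[
\Sigma_K\to C([-T,T];\cH^\sg(\T^3))
\]
is bounded and uniformly continuous. It therefore extends uniquely to the closure of $\Sigma_K$, and the extension produces solutions of \eqref{YM}. The closure contains every pair of norm less than $K$ which satisfies \eqref{Gauss} and whose connection is irreducible.
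\end{theorem}

\subsection{Outline of the paper and of the method}
The main step is an a priori decomposition of a smooth solution into a rough wave $a$ and a connection $w$ of bounded energy. From now on $D$ and $F$ denote the covariant derivative and the curvature of $w$, and $\vn{\cdot}_q$ is the $L^q_x$ norm. We set
\[
\ep=\tfrac12\big(s-\tfrac12\big).
\]

\begin{proposition}[Decomposition]\label{Dec}
There are $p=p(s)\in(3,4)$ and $K_*=K_*(s,T,K)$ such that every solution with data in $\Sigma_K$ can be written on $[0,T]$ as $A=w+a$, $E=\tilde E+e$, where
\begin{equation}\label{weq}
\pt_tw=\tilde E-r,\qquad \pt_t\tilde E_i=D_jF_{ji}-D_if+J_i .
\end{equation}
Here $a=\sum_Na_N$, and there are fields $b_j=\sum_Nb_{N,j}$ such that for almost every $t$
\begin{gather}
\vn{F}_2+\vn{\tilde E}_2+\vn{r}_2+\vn{Dr}_2+\vn{J}_2+\vn{e-D_jb_j}_2+\vn{f}_p+\vn{D\cdot a}_p\le K_*,\label{dec1}\\
\vn{(a_N,b_N)}_\infty\le K_*N^{-\ep},\qquad \vn{(a_N,b_N)}_4+N^{-1}\vn{D(a_N,b_N)}_4\le K_*N^{-s}\log^2N.\label{dec2}
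\end{gather}
The fields $w,a,\tilde E,e,f$ are Lipschitz in $t$ with values in $C^\infty(\T^3)$.
\end{proposition}

These bounds are gauge-invariant if $w$ is transformed as a connection and the other fields by conjugation. The rough wave has the form $a_N=\sum_\ka W_{N,\ka}\phi_{N,\ka}$, with caps of size $N^{-1/2}$. The matrix $W_{N,\ka}$ is the parallel transport along light rays of direction $\om_\ka$, smoothed covariantly at the length $N^{-1/2}$.

After the preliminaries in Section \ref{SecPre}, Section \ref{SecCov} proves smoothing and orthogonality estimates whose constants do not depend on the connection. Section \ref{SecAmp} constructs and estimates the matrices $W$. Section \ref{SecEn} contains the energy estimate which proves Proposition \ref{Dec}.

Section \ref{SecLoc} turns these invariant bounds into convergence. Call two sequences of solutions \emph{close} on a set of times if, for every $\sg<s$, both are bounded in $\cH^\sg$ and their difference tends to zero in $\cH^\sg$, uniformly on that set.

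\begin{proposition}[Stability]\label{Stab}
There is $\tau=\tau(s,K_*)>0$ such that two sequences of solutions with data in $\Sigma_K$ which are close at $t_0\in[0,T]$ are close on $[t_0,t_0+\tau]\cap[0,T]$.
\end{proposition}

\subsection{Reduction of Theorem \ref{Torus} to Propositions \ref{Dec} and \ref{Stab}}
The set $\Sigma_K$ is bounded in $\cH^\sg$ for every $\sg<s$. Hence two sequences of data in $\Sigma_K$ whose distance tends to zero are close at $t=0$. Finitely many applications of Proposition \ref{Stab} show that the solutions are close on $[0,T]$. Negative times are treated in the same way. This gives boundedness and uniform continuity. For $\sg>\frac12$ the nonlinear terms in \eqref{YM} and \eqref{Gauss} are continuous from $\cH^\sg$ to distributions, so limits are solutions.

Now let $(A,E)=\phi[0]+v$ satisfy \eqref{Gauss}, with $A$ irreducible and $\vn{\phi}_{\mathcal Y^s_T}+\vn{v}_{\cH^1}<K$. Truncation to $|k|<4^n$ increases neither norm. By \eqref{prod1} the error in \eqref{Gauss} tends to zero in $H^{-1}$. Lemma \ref{LemGauss} removes it by a correction of $E$ which tends to zero in $L^2$, and which is smooth by elliptic regularity. \qed

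\subsection{Reduction of Theorem \ref{Main} to Theorem \ref{Torus}}
It suffices to work with fixed $T\ge1$ and $s'\in(\frac12,s)$. Write $B_\lambda=B(0,\lambda)$, and let $\chi\in C_c^\infty(B_{5T})$ equal $1$ on $B_{4T}$. We regard $B_{10T}$ as a subset of the torus of period $30T$, where Theorem \ref{Torus} holds by scaling. Let $\bP$ be the Leray projection onto divergence-free fields of mean zero.

{\bf Step 1.} (The random part.) Let $\phi^{(j)}$ be the periodic free wave with data $\bP(\chi u^{(j)})$. Since $\hat\chi$ decays rapidly, its coefficients satisfy $\sum_k|k|^\sg|c_k^{(j)}|\ls\vn{u^{(j)}}_{\cH^\sg}$. Apply Lemma \ref{LemRandom}, with $s'<\sg<s$, to the blocks $2^{n-1}<|m_j|\le2^n$. Their expected norms decay geometrically. Thus the waves $\phi^n$ with data $\bP(\chi u^n)$ converge in $\mathcal Y^{s'}_T$ almost surely. The inequalities of Khintchine and Bernstein give in the same way that $u^n\to u$ in $\cH^{s'}$ and $u^n_1\to u_1$ in $W^{-1/2,3}$. Fix a realization with these properties. They do not involve $v$.

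By \eqref{prod1} and Lemma \ref{LemGauss} the data $(\bar A,\bar E)$ and $(\bar A^n,\bar E^n)$ are well defined, and $(\bar A^n,\bar E^n)-u^n\to(\bar A,\bar E)-u$ in $\cH^1$. Elliptic regularity gives $\bar E^n\in H^\infty$.

{\bf Step 2.} (Periodic data.) Let $\Omega$ be the complement of $\overline{B_{3T}}$ in the torus. Let $(\mathbf e_i)$ be a basis of $\g$, and let $\zeta_i\neq0$ be bump functions supported in disjoint small balls of the annulus $B_{10T}\setminus \overline{B_{6T}}$. Put
\[
\underline A^n=\chi\bar A^n+\Big(\sum_i\zeta_i\mathbf e_i,0,0\Big).
\]
These connections and their limit are irreducible on $\Omega$. Indeed, a parallel $\xi$ is constant on the annulus outside the small balls. In the $i$-th ball $[\mathbf e_i,\xi]$ is parallel and vanishes where the curvature does not, so it vanishes identically. The constant is therefore central, and $\xi$ equals it on the connected set $\Omega$.

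The error $\mu^n$ of $(\underline A^n,\chi\bar E^n)$ in \eqref{Gauss} vanishes on $B_{4T}$ and converges in $H^{-1}$ by \eqref{prod1}. Let $\xi^n$ be given by Lemma \ref{LemGauss} on $\Omega$, and put $\underline E^n=\chi\bar E^n+1_\Omega\bD\xi^n$. Then $(\underline A^n,\underline E^n)$ lies in $\cH^1$, satisfies \eqref{Gauss} and equals $(\bar A^n,\bar E^n)$ on $B_{3T}$. Since $\dv(\chi u^n)=\nabla\chi\cdot u^n$, the pairs $(\underline A^n,\underline E^n)-\phi^n[0]$ converge in $\cH^1$. By Theorem \ref{Torus} the corresponding periodic solutions converge in $C([-T,T];\cH^\sg)$ for $\sg<s'$.

{\bf Step 3.} (Finite speed of propagation.) Fix $n$. The $n$-th periodic solution is the limit of smooth solutions $(A',E')$ whose data converge in $\cH^1$. The differences $A'-A^n$, $E'-E^n$, $F[A']-F[A^n]$ solve a symmetric hyperbolic system. Its principal part is that of Maxwell's equations, with the covariant derivatives of $A'$. The remaining terms are linear, with coefficients bounded by $1+|E^n|+|F[A^n]|$. The energy inequality in the cone $|x|+|t|<3T$ shows that the periodic solution equals $(A^n,E^n)$ there, for $|t|\le T$. This proves convergence on $[-T,T]\times B_T$. Independence of $v^n$ follows by interlacing two sequences, and continuity in $v$ by a diagonal argument. \qed

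\subsection{Heuristics and related work}

\begin{remark}[The exponent $\frac12$]
Suppose the curvature of $w$ has size $R$ in $L^2$. A Wilson line is bounded, and its covariant gradient has size $R$ in $L^2$. After smoothing at a length $\ell$ it misses its transport equation by $\ell R$, and its Laplacian has size $R/\ell$. On a wave of frequency $N$ and amplitude $N^{-s}$ this causes an error $N^{-s}(N\ell+\ell^{-1})R$. The choice $\ell=N^{-1/2}$ gives $N^{1/2-s}R$. The self-interaction of the rough wave will be bounded by $N^{1-2s}R$. Both are summable exactly when $s>\frac12$.

The I-method adds up increments over many local existence intervals. Here the estimate is made once, on all of $[0,T]$. The method does not reach general data, because a single wave packet of size one in $H^s$ has $\mathcal Y^s_T$ norm about $N$.
\end{remark}

\begin{remark}[Sources of the ideas]
The frequency splitting goes back to Bourgain \cite{Bo}, and the energy estimate for the remainder of a random wave to \cite{BT14}. Rough evolutions adapted to the lower frequencies appear in \cite{Br,DNY,KLS}; see also \cite{BR}. The constructions in \cite{Br,DNY,KLS} use the independence of high and low frequencies. Our $W$ depends on the entire solution, and independence is replaced by Lemmas \ref{LemOrth} and \ref{LemL4}.

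Amplitudes transported covariantly along light rays are used in \cite{KR}. The direction-dependent gauge $g_{N,\om}$ below is a variant of the renormalizations in \cite{RT,KS,KT}, written as an ordered product as in \cite{Tao01}. Section \ref{SecLoc} follows the Coulomb gauge argument of \cite{KM94,KM95}.
\end{remark}

\section{Preliminaries}\label{SecPre}

We write $O_2(m)$ for a term whose $L^2_x$ norm is $\ls m$. Constants may always depend on $G$.

\subsection{Products and the constraint}
The fractional Leibniz rule and Sobolev embedding give
\begin{align}
\Big|\int f_1f_2f_3\,dx\Big|&\ls\vn{f_1}_{H^{1/2}}\vn{f_2}_{H^1}\vn{f_3}_{L^2+W^{-1/2,3}},\label{prod1}\\
\vn{f_1f_2}_{H^{1/2}}&\ls\vn{f_1}_{H^1+(L^\infty\cap W^{1/2,4})}\vn{f_2}_{H^1}.\label{prod2}
\end{align}
On $\R^3$ one may replace $H^1$ by $\dot H^1$ in \eqref{prod1}.

\begin{lemma}\label{LemGauss}
Let $\Omega$ be $\R^3$, a torus, or a torus with a closed ball removed. Let $\mathcal V$ be $\dot H^1$ in the first case, and $H^1(\Omega)$ modulo central constants otherwise. Let $A\in L^3$, and in the last two cases assume that it is irreducible on $\Omega$. For each $\mu\in\mathcal V^*$ there is a unique $\xi\in\mathcal V$ with $\int_\Omega(\bD\xi,\bD\zeta)=\langle\mu,\zeta\rangle$ for all $\zeta\in\mathcal V$. The same holds for all connections near $A$ in $L^3$, and $\bD\xi\in L^2$ is continuous in $(A,\mu)$.
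\end{lemma}

\begin{proof}
The form is continuous in $A\in L^3$. By the Lax-Milgram lemma it suffices to show that it is coercive. On $\R^3$, Kato's inequality $|\nabla|\xi||\le|\bD\xi|$ gives $\vn{\xi}_6\ls\vn{\bD\xi}_2$, and so $\vn{\nabla\xi}_2\ls(1+\vn{A}_3)\vn{\bD\xi}_2$. In the other cases $\xi\mapsto[A,\xi]$ is compact from $H^1$ to $L^2$, and coercivity follows from irreducibility.
\end{proof}

A covariant divergence $\mu=\bD\cdot E$ annihilates central constants. When a ball is removed, assume that $\mu$ vanishes near it. Then $E+1_\Omega\bD\xi$ satisfies \eqref{Gauss}.

\subsection{Random waves}

\begin{lemma}\label{LemRandom}
If $s'<\sg$ and $\phi^{(j)}$ has coefficients $c^{(j)}_k$, then
\[
\mathbb E\Big\|\sum_j\gamma_j\phi^{(j)}\Big\|_{\mathcal Y^{s'}_T}^2\ls_T\sum_j\Big(\sum_k|k|^\sg|c_k^{(j)}|\Big)^2 .
\]
\end{lemma}

\begin{proof}
On $[-T,T]\times\T^3$ we have $\vn{\psi}_{L^\infty}\ls N^{4/q}(\vn{\psi}_{L^q}+N^{-1}\vn{\nabla_{t,x}\psi}_{L^q})$ for $q>4$. Khintchine's inequality gives
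\[
\mathbb E\vn{\varphi_{N,\ka}}^2_{L^\infty_{t,x}}\ls N^{8/q}\sum_j\Big(\sum_{N\le|k|<4N,\ k/|k|\in\ka}|c_k^{(j)}|\Big)^2.
\]
Sum over $\ka\in\mathcal K_l$, over the $O(1+\log N)$ values of $l$, and over $N$, with $q$ large.
\end{proof}

\subsection{Wave estimates and Uhlenbeck's theorem}
Let $\psi,\psi'$ be free waves on a time interval of length at most one, and let $Q_{ij}(\psi,\psi')=\pt_i\psi\,\pt_j\psi'-\pt_j\psi\,\pt_i\psi'$. We use the Strichartz estimates and the null form estimates of Klainerman and Machedon \cite{KM93,KM94}:
\begin{gather}
\vn{\psi}_{L^4_{t,x}}\ls\vn{\psi[0]}_{\cH^{1/2}},\qquad \vn{\psi}_{L^2_tL^q_x}\ls_q\vn{\psi[0]}_{\cH^1}\quad(q<\infty),\label{Str}\\
\vn{Q_{ij}(\psi,\psi')}_{L^2_{t,x}}\ls\vn{\psi[0]}_{\cH^2}\vn{\psi'[0]}_{\cH^1},\qquad
\vn{Q_{ij}(\psi,\psi')}_{L^2_tH^{-1}}\ls\vn{\psi[0]}_{\cH^1}\vn{\psi'[0]}_{\cH^1}.\notag
\end{gather}
They hold on $\T^3$ by finite speed of propagation. We have $(\bP\psi)_j\pt_j\psi'=Q_{ij}(\Delta^{-1}\pt_i\psi_j,\psi')$ and $\bP(\psi\nabla\psi')_j=\Delta^{-1}\pt_iQ_{ij}(\psi,\psi')$. Hence
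\begin{equation}\label{null}
\vn{(\bP\psi)_j\pt_j\psi'}_{L^2_{t,x}}+\vn{\bP(\psi\nabla\psi')}_{L^2_{t,x}}\ls\vn{\psi[0]}_{\cH^1}\vn{\psi'[0]}_{\cH^1}.
\end{equation}

Uhlenbeck's weak compactness theorem \cite{Uh} is used in the following form. For each $K_*$ there is $C$ such that every smooth connection $w$ on $\T^3$ with $\vn{F}_2\le K_*$ has a smooth gauge transform with $\vn{h\cdot w}_{H^1}\le C$.

\section{Covariant smoothing and orthogonality}\label{SecCov}

In this section $w$ is any smooth connection on $\T^3$, $\Delta_w=D_jD_j$ and $N\ge4$. No constant depends on $w$.

An element of $\g$ which multiplies a matrix in $\operatorname{End}(\g)$ is understood through the adjoint representation. Two kinds of such matrices occur. On \emph{amplitudes} ($W,U,\tilde U,\mathcal P$) we set $D_jW=\pt_jW+w_jW$. On \emph{gauge factors} ($g,\Theta,V$) we set $D_jg=\pt_jg+[w_j,g]$. Then
\[
D(W\psi)=(DW)\psi+W\nabla\psi,\qquad D(gU)=(Dg)U+g\,DU.
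\]
The bound $|U|\le1$ refers to the operator norm.

Kato's inequality gives $\vn{\Psi}_4\ls\vn{\Psi}_2+\vn{D\Psi}_2$. The diamagnetic inequality \cite{HSU} says that the kernel of $e^{\tau\Delta_w}$ is bounded pointwise by that of $e^{\tau\Delta}$. The same then holds for resolvents. If $\cL$ is a first order operator and $[\cL,D_k]$ is multiplication by $\alpha_k$, then
\begin{equation}\label{comm}
[\cL,\Delta_w]\Psi=D_k(\alpha_k\Psi)+\alpha_kD_k\Psi .
\end{equation}
We also have
\begin{equation}\label{Boch}
\vn{D\Psi}_4^2\ls\vn{\Psi}_\infty\vn{D^2\Psi}_2,\qquad \vn{D^2\Psi}_2\ls\vn{\Delta_w\Psi}_2+\vn{F}_2\vn{\Psi}_\infty .
\end{equation}
The first bound is an integration by parts. For the second, \eqref{comm} with $\cL=D_j$ gives
\[
\vn{D^2\Psi}_2^2\le\vn{\Delta_w\Psi}_2^2+C\vn{F}_2\big(\vn{\Psi}_\infty\vn{D^2\Psi}_2+\vn{D\Psi}_4^2\big),
\]
and we insert the first.

\subsection{Smoothing}
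Let $S_N=(1-N^{-1}\Delta_w)^{-1}$.

\begin{lemma}\label{LemS}
Let $|\tilde U|\le1$ and $U=S_N\tilde U$. Then $|U|\le1$ and $\vn{S_ND_j\tilde U}_\infty\ls N^{1/2}$. If $\cL$ and $\alpha$ are as in \eqref{comm}, then
\begin{equation}\label{Calpha}
\cL U=S_N\cL\tilde U+\mathcal C[\alpha],\qquad N^{1/2}\vn{\mathcal C[\alpha]}_2+\vn{D\mathcal C[\alpha]}_2\ls\vn{\alpha}_2 .
\end{equation}
Here $\cL$ may contain a derivative in a parameter on which $w$ and $\tilde U$ depend.
\end{lemma}

\begin{proof}
The diamagnetic inequality gives $|U|\le1$, and $|S_N(x,y)|\ls Nd^{-1}e^{-cdN^{1/2}}$ with $d=|x-y|$. Away from $x$ the kernel solves the homogeneous equation in $y$. Caccioppoli's inequality $\int\eta^2|D_yS_N|^2\le4\int|\nabla\eta|^2|S_N|^2$ therefore yields
\[
\int_{d\le|x-y|\le2d}|D_yS_N(x,y)|\,dy\ls Nd\,e^{-cdN^{1/2}}.
\]
The sum over dyadic $d$ is $\ls N^{1/2}$, which proves the second claim.

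Next, $|\Delta_wU|=N|U-\tilde U|\le2N$. Integration by parts gives
\[
\int|DU|^2\eta^2\ls N\int\eta^2+\int|DU|\,|\eta|\,|\nabla\eta| .
\]
Taking $\eta=|\Psi|$ we obtain
\begin{equation}\label{Hardy}
\big\||DU|\,\Psi\big\|_2\ls N^{1/2}\vn{\Psi}_2+\vn{D\Psi}_2 .
\end{equation}
By \eqref{comm}, $\mathcal C=\cL U-S_N\cL\tilde U$ solves $(N-\Delta_w)\mathcal C=D_k(\alpha_kU)+\alpha_kD_kU$. Pair this equation with $\mathcal C$ and use \eqref{Hardy}.
\end{proof}

\subsection{Orthogonality}
Let $2^l\le N^{1/2}$. Consider $\g$-valued functions $\psi_\ka$, $\ka\in\mathcal K_l$, with spectrum in $\{N\le|k|<4N,\ \pm k/|k|\in\ka\}$. Put $[\psi]_l=(\sum_\ka\vn{\psi_\ka}_\infty^2)^{1/2}$.

\begin{lemma}\label{LemOrth}
For any amplitudes $\Psi_\ka$,
\[
\Big\|\sum_{\ka\in\mathcal K_l}\Psi_\ka\psi_\ka\Big\|_2\ls[\psi]_l\,\log N\,\max_\ka\big(\vn{\Psi_\ka}_2+2^lN^{-1}\vn{D\Psi_\ka}_2\big).
\]
\end{lemma}

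\begin{proof}
Taking components, we may assume that $\psi_\ka$ is scalar and $\Psi_\ka$ is $\g$-valued. Let $\nu_0=2^{-l}N$ and $H_\nu=e^{\nu^{-2}\Delta_w}$. We claim that for $\nu_0\le\nu\le N$
\begin{equation}\label{Bessel}
\Big\|\sum_\ka\psi_\ka H_\nu\Phi_\ka\Big\|_2^2\ls(\nu/\nu_0)^2\sum_\ka\vn{\psi_\ka}_\infty^2\vn{\Phi_\ka}_2^2 .
\end{equation}
Normalize $\vn{\psi_\ka}_\infty=1$. By duality we must show $\sum_\ka\vn{H_\nu(\psi_\ka\Phi)}_2^2\ls(\nu/\nu_0)^2\vn{\Phi}_2^2$.

Choose a trigonometric polynomial $\eta$ of degree $O(\nu)$ with $\eta(y)\simeq(1+\nu|y|)^{-4}$. For example, rescale and periodize $(1+|\cdot|)^{-4}*|\zeta|^2$ with $\hat\zeta\in C_c^\infty$. For fixed $x$ the functions $\eta(\cdot-x)\psi_\ka$ have $L^2$ norm $\ls\nu^{-3/2}$. Their spectra lie in $O(\nu)$-neighborhoods of sectors of width $\nu_0$, so they overlap $O((\nu/\nu_0)^2)$ times. Bessel's inequality gives
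\[
\sum_\ka\Big|\int H_\nu(x,y)\Phi(y)\psi_\ka(y)\,dy\Big|^2\ls(\nu/\nu_0)^2\nu^{-3}\int\frac{|H_\nu(x,y)|^2}{\eta(y-x)^2}|\Phi(y)|^2dy .
\]
By the diamagnetic inequality the integral of the quotient over $x$ is $\ls\nu^3$. This proves \eqref{Bessel}.

Now write, with $\nu$ dyadic,
\[
\Psi=H_{\nu_0}\Psi+\sum_{\nu_0<\nu\le N}H_\nu(1-e^{3\nu^{-2}\Delta_w})\Psi+(1-H_N)\Psi .
\]
The spectral theorem gives $\vn{(1-e^{\tau\Delta_w})\Psi}_2\le\tau^{1/2}\vn{D\Psi}_2$. Apply \eqref{Bessel} to all terms but the last. For the last use $\sum_\ka\vn{\psi_\ka}_\infty\ls2^l[\psi]_l$.
\end{proof}

The next lemma is what makes the self-interaction of the rough wave linear in the curvature.

\begin{lemma}\label{LemL4}
Let $N=4^n$ and $R\ge1$. Let $W_\om$, $\om\in\mathbb S^2$, satisfy $|W_\om|\ls1$ and $\vn{DW_\om}_2+\vn{\nabla_\om W_\om}_2\ls R$. Given $\psi_\ka$ for $\ka\in\mathcal K_n$, define $\psi_\ka$ for larger caps by summation. Then
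\[
\Big\|\sum_{\ka\in\mathcal K_n}W_{\om_\ka}\psi_\ka\Big\|_4\ls R^{1/2}\log^2N\,\max_{l\le n}[\psi]_l .
\]
\end{lemma}

\begin{proof}
Normalize the maximum to be $1$, and let $\hat\ka$ be the parent of $\ka$. The sum equals
\[
\sum_{\ka\in\mathcal K_0}W_{\om_\ka}\psi_\ka+\sum_{l=1}^nz_l,\qquad z_l=\sum_{\ka\in\mathcal K_l}(W_{\om_\ka}-W_{\om_{\hat\ka}})\psi_\ka .
\]
The first term is bounded, and $\vn{z_l}_\infty\ls2^l$. Lemma \ref{LemOrth} gives $\vn{z_l}_2\ls(2^{-l}+2^lN^{-1})R\log N\ls2^{-l}R\log N$. Hence $\vn{z_l}_4^2\ls R\log N$.
\end{proof}

\section{The adapted rough wave}\label{SecAmp}

Fix a solution with data $\phi[0]+v\in\Sigma_K$, where $\vn{\phi}_{\mathcal Y^s_T}+\vn{v}_{\cH^1}<K$. The data are smooth, so $\phi[0]\in\cH^1$. After moving a tail into $v$ we may assume that $\phi$ has finitely many Fourier modes.

In this section and the next, implicit constants depend on $s,T,K$. They do not depend on the power $N_0$ of $4$, which is chosen large in terms of $s,T,K$. Sums over $M,N$ start at $N_0$, and
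\[
R=N_0^{1/2},\qquad\text{so that }R\le N^{1/2}.
\]
At frequency $N$, a sum over $\ka$ runs over the caps of size $2^{-l}=N^{-1/2}$. Thus
\begin{equation}\label{l1}
\sum_\ka\vn{\varphi_{N,\ka}}_\infty\ls N^{1/2-s}=N^{-2\ep}.
\end{equation}
Given $\om\in\mathbb S^2$, write $D_\parallel=\om\cdot D$, $D_\perp=D-\om D_\parallel$ and $\Delta_\perp=D_\perp\cdot D_\perp$. The same notation is used for other derivatives. The gradient in the parameter $\om$ is $\nabla_\om$. Errors will be measured by
\[
\vn{\Psi}_{(N)}=\inf_{\Psi=\Psi_1+\Psi_2}\big(N^{-1/2}\vn{\Psi_1}_2+N^{-1}\vn{D\Psi_1}_2+\vn{\Psi_2}_2\big).
\]
Suppose $\psi_\ka$ is as in Lemma \ref{LemOrth} and $\vn{\psi_\ka}_\infty\ls\vn{\varphi_{N,\ka}}_\infty$. That lemma for $\Psi_1$ and \eqref{l1} for $\Psi_2$ give
\begin{equation}\label{orth}
\Big\|\sum_\ka\Psi_\ka\psi_\ka\Big\|_2\ls N^{-\ep}\max_\ka\vn{\Psi_\ka}_{(N)} .
\end{equation}

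\subsection{Symbols}
The spectrum of $\varphi_{N,\ka}$ lies in a box of dimensions $N\times N^{1/2}\times N^{1/2}$. A symbol which is smooth on the scale of this box acts on $L^\infty$ with norm comparable to its size. Since $k\cdot c_k=0$, for $\om=\om_\ka$ we get
\begin{equation}\label{sym1}
N^{-1/2}\vn{\nabla_\perp\phi_{N,\ka}}_\infty+\vn{(\pt_t+\nabla_\parallel)\phi_{N,\ka}}_\infty+N^{1/2}\vn{\om\cdot\phi_{N,\ka}}_\infty\ls\vn{\varphi_{N,\ka}}_\infty .
\end{equation}
For arbitrary $\om$ let $\vartheta^\om_{M,\ka}$ be the free wave with
\begin{equation}\label{theta}
(1+\pt_t+\nabla_\parallel)\vartheta^\om_{M,\ka}=\om\cdot\phi_{M,\ka}.
\end{equation}
It is the real part of the result of applying to $\varphi_{M,\ka}$ the symbol
\[
\frac{\om-k/|k|}{1-i(|k|-\om\cdot k)} .
\]
Put $d=M^{-1/2}+|\om-\om_\ka|$. The denominator has size $Md^2$, so the symbol has size $(Md)^{-1}$. It is smooth on the scale of the box, and $\nabla_\om$ costs at most $M^{1/2}$. Also $|k_\perp|\ls Md$ and $\sum_\ka(Md)^{-2}\ls M^{-1}\log M$. Therefore, for $i\le1$ and $j\le2$,
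\begin{equation}\label{sym2}
\sum_\ka\vn{\nabla_\om^i\nabla_{t,x}^j\vartheta^\om_{M,\ka}}_\infty\ls M^{\frac i2+j-1-2\ep}\log M,\qquad
\vn{\nabla\nabla_\perp\vartheta^\om_{M,\ka}}_\infty\ls M\vn{\varphi_{M,\ka}}_\infty .
\end{equation}

\subsection{Definition of the amplitudes}
Let $w$ be a spatial connection on $[0,T]\times\T^3$. We define $W_{N,\om}$ by induction on $N\ge N_0$, and write $W_{N,\ka}=W_{N,\om_\ka}$. Given the amplitudes for $M<N$, put
\begin{gather*}
a_M=\sum_\ka W_{M,\ka}\phi_{M,\ka},\qquad \Theta_{M,\om}=\sum_\ka W_{M,\ka}\vartheta^\om_{M,\ka},\qquad g_{N,\om}=e^{-\Theta_{N/4,\om}}\cdots e^{-\Theta_{N_0,\om}},\\
a_{<N}=\sum_{M<N}a_M,\qquad \cD=D+a_{<N},\qquad \cL_{N,\om}=\pt_t+\cD_\parallel .
\end{gather*}
For $N=N_0$ the sum $a_{<N}$ and the product are empty. The frequency in $\cD$ is that of the object it acts on. Let $\mathcal P_{N,\om}$ be the \emph{Wilson line}, defined by $\cL_{N,\om}\mathcal P_{N,\om}=0$ and $\mathcal P_{N,\om}(0)=I$. Finally let
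\begin{equation}\label{defW}
\tilde U=g_{N,\om}^{-1}\mathcal P_{N,\om},\qquad U=S_N\tilde U,\qquad W_{N,\om}=g_{N,\om}U,\qquad a[w]=\sum_Na_N .
\end{equation}
The factor $g$ removes from $\mathcal P$ the oscillations caused by $a_{<N}$, so that they are not smoothed away. Both $g$ and $\mathcal P$ are orthogonal matrices. Hence, for every $w$,
\begin{equation}\label{sup}
|W_{N,\om}|\le1,\qquad\vn{a_N}_\infty\le N^{-\ep},\qquad\vn{a[w]}_\infty\ls N_0^{-\ep}.
\end{equation}

\begin{lemma}\label{LemFix}
There is a connection $w$, Lipschitz on $[0,T]$ with values in $C^\infty(\T^3)$, such that $A=w+a[w]$.
\end{lemma}

\begin{proof}
Let a prime denote the derivative along a segment of smooth connections, and let $m=\vn{w'}_{L^\infty L^2}$. Suppose $\vn{W_M'}_2\le C_0m$ for $M<N$. If $N_0$ is large in terms of $C_0$, then \eqref{l1} and \eqref{sym2} give $\vn{a_{<N}'}_2+\vn{g'}_2\le m$. The flow of $\cL_N$ is isometric on $L^2$, and $\cL_N\mathcal P'=-\om\cdot(w'+a_{<N}')\mathcal P$. So $\vn{\mathcal P'}_2\ls m$. By \eqref{Calpha}, $U'=S_N\tilde U'+\mathcal C[w']$. Thus $\vn{W_N'}_2\ls m$ with a constant independent of $C_0$, and the induction closes. By \eqref{l1}, $w\mapsto A-a[w]$ has Lipschitz constant at most $\frac12$ in $L^\infty L^2$. Its iterates starting from $A$ are smooth and converge.

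It remains to bound the iterates in higher norms. These bounds are only qualitative. They may depend on $A$ and on the finitely many frequencies present. By \eqref{sup} the iterates are bounded in $L^\infty$. Since $U$ and $\Delta_wU$ are bounded, elliptic regularity bounds the iterates in $L^\infty_tC^{1/2}_x$. If $w$ is bounded in $L^\infty_tC^{k+1/2}_x$, then Schauder estimates and induction on $N$ bound $a[w]$ in $L^\infty_tC^{k+3/2}_x$. So all spatial derivatives are bounded, and hence so are those of $\pt_t\mathcal P$. Repeating the first paragraph with $\pt_t$ in place of the prime gives $\vn{\pt_ta[w]}_{L^\infty L^2}\le\frac12\vn{\pt_tw}_{L^\infty L^2}+C$. The elliptic equation for $\pt_tU$ gives $\vn{\pt_ta[w]}_{H^{k+1}}\le C_k(1+\vn{\pt_tw}_{H^k})$. Thus the time derivatives of the iterates are bounded in every $H^k$.
\end{proof}

From now on $w$ is this connection and $a=a[w]$. By \eqref{sup}, $\vn{w(0)}_2\ls1$.

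\subsection{Bounds on the amplitudes}
Let $\rho(t)=R+\vn{\pt_tw(t)}_2$. Assume that on an interval $[0,t_*]\subset[0,T]$
\begin{equation}\label{boot}
\vn{F(t)}_2\le R,\qquad\int_0^{t_*}\rho\,dt\le5TR ,
\end{equation}
where $|F|^2=\sum_{j<k}|F_{jk}|^2$.

\begin{proposition}\label{PropW}
For all $N,\om$ and almost every $t\le t_*$, the matrices $W=W_{N,\om}$ and $Z=Z_{N,\om}=\cL_{N,\om}W$ satisfy
\begin{gather}
\vn{DW}_2+\vn{\nabla_\om W}_2\ls R,\qquad\vn{DW}_4\ls N^{1/4}R^{1/2},\qquad\vn{D^2W}_2\ls N,\label{W1}\\
N^{1/2}\vn{Z}_2+\vn{DZ}_2\ls\rho,\label{W2}\\
\vn{DD_\perp W}_2\ls N^{1/2}R,\qquad
\Big\|\Delta_\perp W+\sum_{M<N}(\Delta_\perp\Theta_{M,\om})W\Big\|_{(N)}\ls R.\label{W3}
\end{gather}
\end{proposition}

\begin{proof}
We suppress $\om$. Assume \eqref{W1} and \eqref{W2} with a constant $C_0$ at all frequencies $M<N$.

{\bf Step 1.} (The lower frequencies.) Every bound in this step comes with a factor $C(C_0)M^{-2\ep}\log M$, which is at most $M^{-\ep}$ for $N_0$ large. The later steps use only the resulting inequalities. Their constants are therefore independent of $C_0$, which closes the induction.

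Write $D\Theta_M=\beta_M+X_M$, where $\beta_M=\sum W_{M,\ka}\nabla\vartheta_{M,\ka}$ and $X_M=\sum(DW_{M,\ka})\vartheta_{M,\ka}$. The triangle inequality, \eqref{l1}, \eqref{sym2} and $R\le M^{1/2}$ give
\begin{gather}
M\vn{\Theta_M}_\infty+\vn{\nabla_\om\Theta_M}_\infty+\vn{\beta_M}_\infty+\vn{X_M}_4\le M^{-\ep},\label{T1}\\
\vn{DX_M}_2+\Big\|D^2\Theta_M-\sum_\ka W_{M,\ka}\nabla^2\vartheta_{M,\ka}\Big\|_2\le M^{-\ep}R,\label{T2}\\
\vn{D^2\Theta_M}_2+\vn{Da_M}_2\le M^{1-\ep}.\label{T3}
\end{gather}
Lemma \ref{LemOrth} and the second bound in \eqref{sym2} estimate $\sum W_{M,\ka}\nabla\nabla_\perp\vartheta_{M,\ka}$ in $L^2$ by $C(C_0)M^{1-s}\log M$. Hence
\begin{equation}\label{T4}
\vn{DD_\perp\Theta_M}_2\le M^{1/2-\ep}.
\end{equation}
By \eqref{theta}, $\cL_{M,\om}\Theta_M=\om\cdot a_M+Q_M$, where
\[
Q_M=\sum_\ka\big(Z_{M,\om_\ka}+(\om-\om_\ka)\cdot\cD W_{M,\ka}-W_{M,\ka}\big)\vartheta_{M,\ka}.
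\]
The bracket and its $\om$-derivative have $L^2$ norm at most $C(C_0)\rho$. Its covariant gradient has $L^2$ norm at most $C(C_0)(M+\rho)$. Put $\vn{\Psi}_\sharp=\vn{\Psi}_2+\vn{D\Psi}_2+\vn{\nabla_\om\Psi}_2$. Then \eqref{sym2}, \eqref{sup}, \eqref{T1} and \eqref{T3} give
\begin{equation}\label{T5}
\vn{Q_M}_\sharp+\vn{[\Theta_M,\om\cdot a_M]}_\sharp\le M^{-\ep}\rho .
\end{equation}

{\bf Step 2.} (The gauge $g=g_N$.) We have $Dg=\sum_M\Gamma_M(D\Theta_M)$, where
\[
\Gamma_M(\Psi)=-e^{-\Theta_{N/4}}\cdots e^{-\Theta_{4M}}\int_0^1e^{-\theta\Theta_M}\Psi e^{-(1-\theta)\Theta_M}d\theta\ g_M=-\Psi g+O(M^{-1}|\Psi|).
\]
Split $Dg=\beta+X$ according to $D\Theta_M=\beta_M+X_M$. Differentiating the coefficients of $\Gamma_M$ produces a factor $O(\sum|D\Theta_{M'}|)$, which is bounded in $L^4$. So \eqref{T1}--\eqref{T4} give
\begin{gather}
\vn{\nabla_\om g}_\infty+\vn{\beta}_\infty+\vn{X}_4\ls1,\qquad\vn{DX}_2\ls R,\label{g1}\\
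D_iD_jg=-\sum_{M<N}(D_iD_j\Theta_M)g+O_2(1),\qquad\vn{D^2g}_2\ls N,\qquad\vn{DD_\perp g}_2\ls N^{1/2}.\label{g2}
\end{gather}
In particular $\vn{Dg}_4\ls1$. By Kato's inequality, multiplication by $g^{\pm1}$ is bounded for the norms $\vn{\Psi}_2+\vn{D\Psi}_2$ and $\vn{\Psi}_\sharp$. The same is true of $g_M^{\pm1}$ and $e^{\pm\theta\Theta_M}$.

{\bf Step 3.} (The conjugated transport operator.) We have $\cL_{4M}=\cL_M+\om\cdot a_M$ and $[\cL_M,\Theta_M]=\om\cdot a_M+Q_M$. Therefore
\[
e^{\Theta_M}\cL_{4M}e^{-\Theta_M}=\cL_M+V_M,\qquad V_M=\int_0^1e^{\theta\Theta_M}\big(\theta[\Theta_M,\om\cdot a_M]-Q_M\big)e^{-\theta\Theta_M}d\theta .
\]
Iterating this identity and using \eqref{T5},
\[
\tilde\cL:=g^{-1}\cL_Ng=\pt_t+D_\parallel+V,\qquad V=\sum_{M<N}g_M^{-1}V_Mg_M,\qquad\vn{V}_\sharp\ls\rho .
\]
The matrix $V$ is antisymmetric, so the flow of $\tilde\cL$ is isometric on $L^2$. Moreover
\[
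[\tilde\cL,D_k]=\alpha_k:=\pt_tw_k+\om_jF_{jk}-D_kV,\qquad\vn{\alpha}_2\ls\rho .
\]
From $\tilde\cL\tilde U=0$ we get $\tilde\cL D_k\tilde U=\alpha_k\tilde U$ and $|\tilde\cL\nabla_\om\tilde U|\ls|D\tilde U|+|\nabla_\om V|$. At $t=0$ we have $|D\tilde U|\ls|Dg|+|w|$ and $|\nabla_\om\tilde U|\ls1$. Thus \eqref{boot} yields
\[
\vn{D\tilde U}_2+\vn{\nabla_\om\tilde U}_2\ls R .
\]
By Lemma \ref{LemS}, $Z=g\tilde\cL U=g\,\mathcal C[\alpha]$. This proves \eqref{W2}.

{\bf Step 4.} (Spatial derivatives.) By Lemma \ref{LemS}, $D_jU=Y_j+\mathcal C_j$, where $Y_j=S_ND_j\tilde U$ and $\mathcal C_j=\mathcal C[F_{j\cdot}]$. That lemma, the spectral theorem and \eqref{Boch} give
\begin{equation}\label{YC}
\vn{Y}_\infty\ls N^{1/2},\qquad\vn{D^iY}_2\ls N^{i/2}R\quad(i=0,1,2),\qquad\vn{\mathcal C}_2+\vn{D\mathcal C}_2\ls R .
\end{equation}
Hence $\vn{DU}_2\ls R$ and $\vn{DU}_4^2\ls\vn{D^2U}_2\ls N^{1/2}R$. Also $\nabla_\om U=S_N\nabla_\om\tilde U$. The Leibniz rule for $W=gU$, with \eqref{g1} and \eqref{g2}, now gives \eqref{W1} and the first part of \eqref{W3}.

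By \eqref{g2}, the expression in the second part of \eqref{W3} equals
\[
2(\beta+X)_\perp\cdot(Y+\mathcal C)_\perp+g\,D_\perp\cdot(Y+\mathcal C)+O_2(1).
\]
The terms $\beta Y$, $\beta\mathcal C$, $X\mathcal C$ and $gD\mathcal C$ are $O_2(R)$; for the third use $L^4\times L^4$. The terms $XY$ and $gDY$ are $O_2(N^{1/2}R)$. Their gradients are $O_2(NR)$, by \eqref{YC}, Step 2 and
\[
\vn{D(XY)}_2\le\vn{DX}_2\vn{Y}_\infty+\vn{X}_4\vn{DY}_4 .
\]
So we may take these two terms as $\Psi_1$ in the definition of $\vn{\cdot}_{(N)}$.
\end{proof}

\section{Energy estimates for the remainder: Proof of Proposition \ref{Dec}}\label{SecEn}

Inside a sum over $\ka$ at frequency $N$ we write $W,Z,\phi,\om$ for $W_{N,\ka},Z_{N,\om_\ka},\phi_{N,\ka},\om_\ka$. Since $\pt_tW=Z-\cD_\parallel W$, we have $\pt_ta_N=e_N+r_N$, where
\[
e_N=\sum_\ka\big(W\pt_t\phi-(\cD_\parallel W)\phi\big),\qquad r_N=\sum_\ka Z\phi .
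\]
Put $b_{N,j}=\sum_\ka W\Delta^{-1}\pt_j\pt_t\phi$ and
\[
e=\sum_Ne_N,\qquad r=\sum_Nr_N,\qquad\tilde E=E-e,\qquad f=D\cdot a+\sum_{M<N}[a_{M,j},a_{N,j}].
\]
The first equation in \eqref{weq} holds, and we define $J$ by the second. In the next three subsections we assume \eqref{boot}.

\subsection{Bounds on the rough wave}
Let $\pi$ be a monomial of degree at most two, and let $\mathfrak m$ be one of $1$, $N^{-1}\nabla_{t,x}$, $\Delta^{-1}\nabla\pt_t$. Lemma \ref{LemL4} and \eqref{W1} give
\begin{equation}\label{L4}
\Big\|\sum_\ka\pi(\om)W\mathfrak m\phi\Big\|_4\ls N^{-s}R^{1/2}\log^2N .
\end{equation}
Terms with a derivative on $W$ are estimated in $L^4$ by \eqref{l1} and \eqref{W1}. We obtain
\begin{equation}\label{L4a}
N\vn{(a_N,b_N)}_4+\vn{D(a_N,b_N)}_4+\vn{e_N}_4\ls N^{1-s}R^{1/2}\log^2N .
\end{equation}
Call a product \emph{balanced} if, for some $M\le N$, one factor has $L^4$ norm $\ls M^{1-s}R^{1/2}\log^2M$ and the other obeys \eqref{L4}. A sum over $M\le N$ of balanced products is
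\begin{equation}\label{bal}
O_2(N^{1-2s}R\log^4N)=O_2(N^{-\ep}R).
\end{equation}

Since $\dv\phi=0$, we have $D\cdot a_N=\sum_\ka\big(D_\perp W\cdot\phi+(D_\parallel W)\,\om\cdot\phi\big)$. By \eqref{orth}, \eqref{sym1}, \eqref{W1} and \eqref{W3} its $L^2$ norm is $\ls N^{-1/2-\ep}R$. By \eqref{l1} its $L^4$ norm is $\ls N^{1/4-\ep}R$. Interpolating, and using \eqref{l1} once more, we find $p=p(s)\in(3,4)$ with
\begin{equation}\label{div}
\vn{D\cdot a}_p+\vn{f}_p+\vn{e-D_jb_j}_2\ls R,\qquad\vn{b_N}_\infty\ls N^{-\ep}.
\end{equation}

\subsection{The error of the rough wave}

\begin{lemma}\label{LemErr}
We have $\vn{r_N}_2+\vn{Dr_N}_2+\vn{\cD_j\cD_ja_N-\pt_te_N}_2\ls N^{-\ep}\rho$.
\end{lemma}

\begin{proof}
By \eqref{W2}, $\vn{NZ}_{(N)}+\vn{DZ}_{(N)}\ls\rho$. So \eqref{orth} proves the bounds for $r_N$. Next, $\pt_t^2\phi=\Delta\phi$ and
\[
\pt_t\cD_\parallel W=\cD_\parallel Z-\cD_\parallel^2W+\om\cdot\pt_t(w+a_{<N})W .
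\]
It follows that
\begin{equation}\label{err}
\begin{aligned}
\cD_j\cD_ja_N-\pt_te_N=\sum_\ka\Big(&2(\cD_jW)(\pt_j+\om_j\pt_t)\phi-Z\pt_t\phi+(\cD_\parallel Z)\phi\\
&+\om\cdot\pt_t(w+a_{<N})\,W\phi+(\cD_\perp\cdot\cD_\perp W)\phi\Big).
\end{aligned}
\end{equation}

The first term is twice
\[
D_\perp W\cdot\nabla_\perp\phi+(D_\parallel W)(\pt_t+\nabla_\parallel)\phi+a_{<N,j}W(\pt_j+\om_j\pt_t)\phi .
\]
Take the bounded factor $a_{<N}$ out of the sum. Then \eqref{orth} and \eqref{sym1} apply, because \eqref{W1} and \eqref{W3} give
\[
\vn{N^{1/2}D_\perp W}_{(N)}+\vn{DW}_{(N)}+\vn{N^{1/2}W}_{(N)}\ls R .
\]

The two terms with $Z$ are treated like $Dr_N$.

In the fourth term write $\pt_ta_M=e_M+r_M$. The contributions of $\pt_tw$ and $r_M$ are bounded by \eqref{l1}. Those of $e_M$ are balanced.

In the last term,
\[
\cD_\perp\cdot\cD_\perp W=\Delta_\perp W+(D_\perp\cdot a_{<N})W+O_2(R).
\]
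The middle term here gives balanced products, since it depends on $\om$ only through $W$ and a quadratic polynomial. By \eqref{W3} and \eqref{orth} we may replace $\Delta_\perp W$ by $-\sum_M(\Delta_\perp\Theta_{M,\om})W$. As $\vartheta$ is a free wave, \eqref{theta} gives $\Delta_\perp\vartheta=(\pt_t-\nabla_\parallel)(\om\cdot\phi-\vartheta)$. Hence, by \eqref{T2} and \eqref{sym2},
\[
\Delta_\perp\Theta_{M,\om}=\om_j\sum_{\ka'}W_{M,\ka'}\pt_t\phi_{M,\ka',j}-\om_i\om_j\sum_{\ka'}W_{M,\ka'}\pt_i\phi_{M,\ka',j}+O_2(M^{-\ep}R).
\]
The two sums do not depend on $\om$, and by \eqref{L4} they give balanced products. The remainder is bounded by \eqref{l1}.
\end{proof}

\subsection{The equations for the remainder}
Expanding the curvature of $A=w+a$ gives
\begin{align*}
\bD_jF_{ji}[A]={}&D_jF_{ji}+\Delta_wa_i+2[a_j,D_ja_i]-D_i(D\cdot a)-[a_j,D_ia_j]\\
&+2[a_j,F_{ji}]+[D\cdot a,a_i]+[a_j,[a_j,a_i]].
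\end{align*}
The second line is $O_2(N_0^{-\ep}R)$ by \eqref{sup}, \eqref{boot} and \eqref{div}. A product of $Da_M$ and $a_N$ with $M\le N$ is balanced. Modulo such products and cubic terms in $a$, we have
\[
\Delta_wa_i+2[a_j,D_ja_i]\equiv\sum_N\cD_j\cD_ja_{N,i},\qquad D_i(D\cdot a)+[a_j,D_ia_j]\equiv D_if .
\]
Thus \eqref{bal} and Lemma \ref{LemErr} give
\begin{equation}\label{J}
\vn{r}_2+\vn{Dr}_2+\vn{J}_2\ls N_0^{-\ep}\rho .
\end{equation}

The term $Df$ in \eqref{weq} is not controlled in $L^2$. We handle it with the constraint, which reads $D\cdot\tilde E=-D\cdot e-[a_j,\tilde E_j+e_j]$. Differentiating $f$, we find for $J_0:=D\cdot\tilde E+\pt_tf$ that
\[
J_0=D\cdot r+[\pt_tw_j+\tilde E_j,a_j]+\sum_{M\le N}[e_{M,j},a_{N,j}]+\sum_{M<N}\big([e_{M,j}+r_{M,j},a_{N,j}]+[a_{M,j},r_{N,j}]\big).
\]
The products $[a_M,e_N]$ with $M<N$ have cancelled. The remaining products involving $e$ are balanced, and so
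\begin{equation}\label{J0}
\vn{J_0}_2\ls N_0^{-\ep}(\rho+\vn{\tilde E}_2).
\end{equation}
Define the gauge-invariant energy
\[
\mathcal E(t)=\vn{\tilde E}_2^2+\vn{F}_2^2+\vn{f}_2^2 .
\]
Use \eqref{weq}, the identity $\pt_tF_{jk}=D_j\pt_tw_k-D_k\pt_tw_j$, and $-\langle\tilde E,Df\rangle=\langle J_0-\pt_tf,f\rangle$. The result is
\begin{equation}\label{dE}
\tfrac12\mathcal E'=\langle\tilde E,J\rangle+\langle f,J_0\rangle-\langle F_{jk},D_jr_k\rangle .
\end{equation}

\subsection{The initial energy}
Here $t=0$, and \eqref{boot} is not assumed. We claim that
\begin{equation}\label{W0}
N^{1/2}\vn{I-W_{N,\om}}_2+\vn{DW_{N,\om}}_2\ls1 .
\end{equation}
If this holds with a constant $C_0$ below $N$, then $\vn{Dg}_2\le1$ for $N_0$ large, by \eqref{sym2}. Since $\mathcal P=I$ and $\vn{w}_2\ls1$, we get $\vn{D\tilde U}_2\ls1$ independently of $C_0$. The spectral theorem gives $N^{1/2}\vn{\tilde U-U}_2+\vn{DU}_2\ls1$, and $I-W=g(\tilde U-U)$. This proves \eqref{W0}. In particular $\vn{N(I-W)}_{(N)}\ls1$.

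Let $\phi^{lo}$ be the part of $\phi$ with $|k|<N_0$, and put $z=\sum_{N,\ka}(I-W)\phi$. Then $\vn{z}_\infty+\vn{Dz}_2\ls1$ by \eqref{l1} and \eqref{orth}. Moreover
\begin{gather*}
w-z=v_0+\phi^{lo},\qquad D\cdot a=[w_j,\phi_j-\phi^{lo}_j]-D\cdot z,\\
\tilde E=v_1+\pt_t\phi^{lo}+\sum_{N,\ka}\big((I-W)\pt_t\phi+(\cD_\parallel W)\phi\big).
\end{gather*}
We have $F=F[w-z]+O(|Dz|+|z|^2)$, $\vn{\phi^{lo}}_\infty\ls1$ and $\vn{\phi^{lo}[0]}_{\cH^1}\ls N_0^{1-s}$. Together with \eqref{orth} this gives
\begin{equation}\label{E0}
\mathcal E(0)\ls N_0^{2-2s}=N_0^{-4\ep}R^2 .
\end{equation}

\subsection{The continuity argument}
Let $t_*\le T$ be maximal such that $\mathcal E\le R^2$ on $[0,t_*]$ and $\int_0^{t_*}\rho\le5TR$. Then \eqref{boot} holds. By \eqref{weq} and \eqref{J}, $\rho\le2R+CN_0^{-\ep}\rho$, so $\rho\le4R$. Now \eqref{J}, \eqref{J0}, \eqref{dE} and \eqref{E0} give
\[
\mathcal E(t)\ls N_0^{-\ep}R^2,\qquad t\le t_* .
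\]
For $N_0$ large both defining inequalities are strict, and so $t_*=T$. The bounds \eqref{dec1} and \eqref{dec2} follow from \eqref{sup}, \eqref{L4a}, \eqref{div} and \eqref{J}, since $N_0$ depends only on $s,T,K$. \qed

\section{The change of gauge and differences of solutions: Proof of Proposition \ref{Stab}}\label{SecLoc}

Denote the two sequences by $(A,E)$ and $(A',E')$, without an index. We may discard finitely many terms. Implicit constants now depend on $K_*$ and on the exponents, while the word ``bounded'' allows a dependence on the sequences.

We use two facts repeatedly. First, in any gauge in which $\vn{w}_{H^1}\ls1$, the bounds \eqref{dec1} and \eqref{dec2} give
\begin{equation}\label{reg}
\vn{(a,b)}_{L^\infty\cap W^{\sg,4}}+\vn{E-\pt_jb_j}_2+\vn{r}_{H^1}+\vn{(A,E)}_{\cH^\sg}\ls1,\qquad\sg<s .
\end{equation}
Second, if $A$ and $h\cdot A$ are bounded in $H^\sg$, $\frac12<\sg<1$, then $h$ is bounded in $H^{1+\sg}$. Indeed, the identity $\nabla h=hA-(h\cdot A)h$ first bounds $h$ in some $W^{1,q}$ with $q>3$, and this space acts on $H^\sg$ by multiplication.

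Fix $\frac12<\sg_0<\min(s,\frac34)$ and $c=\frac12(\sg_0-\frac12)$. Let $P_>$ be the projection to frequencies $|k|>\Lambda$, and put
\[
\Pi^\perp=P_>(1-\bP),\qquad\Pi=1-\Pi^\perp .
\]
We work in the gauge $\Pi^\perp A=0$. Unlike the full Coulomb gauge, it is available for large fields. Since $1+\sg_0-c>\frac32$, the Sobolev product law gives
\begin{equation}\label{small}
\vn{[A,P_>\xi]}_{H^\gamma}\le C\Lambda^{-c}\vn{A}_{H^{\sg_0}}\vn{\xi}_{H^{1+\gamma}},\qquad0\le\gamma\le\sg_0 .
\end{equation}

\subsection{The gauge at time $t_0$}
By Uhlenbeck's theorem there is a smooth $h_1$ with $\vn{h_1\cdot w(t_0)}_{H^1}\ls1$. By the two facts above, $h_1$ is bounded in $H^{1+\sg_0}$, and so $h_1\cdot A'-h_1\cdot A\to0$ in $H^{\sg_0}$. Apply $h_1$ to both solutions. They then have $H^{\sg_0}$ norm at most some $K_1\ls1$ at time $t_0$.

For $\xi=P_>\xi$ write $e^\xi\cdot A=A-\nabla\xi+\mathcal R(\xi,A)$. Each term of $\mathcal R$ is $A$ or $\nabla\xi$ multiplied by a power series in $\xi$ without constant term. The space $H^{1+\sg_0-c}$ is an algebra acting on $H^{\sg_0}$, and the norm of $\xi$ in it is at most $\Lambda^{-c}\vn{\xi}_{H^{1+\sg_0}}$. Hence, for $\Lambda=\Lambda(K_1)$ large, the equation
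\[
\nabla\xi=\Pi^\perp(A+\mathcal R(\xi,A))
\]
is solved by contraction in a ball of radius $O(K_1)$ in $H^{1+\sg_0}$. The solution is Lipschitz in $A$, and it is smooth by elliptic regularity. Transform $A$ by $e^\xi$ and $A'$ by the corresponding $e^{\xi'}$. At time $t_0$ we now have
\begin{equation}\label{start}
\Pi^\perp A=\Pi^\perp A'=0,\qquad\vn{A}_{H^{\sg_0}},\vn{A'}_{H^{\sg_0}}\le K_1+1,\qquad(A-A',E-E')\to0\text{ in }\cH^{1/2}.
\end{equation}
Fix $\Lambda$ so large that, in addition, $C\Lambda^{-c}(K_1+2)$ is small in \eqref{small}.

\subsection{Continuation of the gauge}
Let $h$ be the total transformation from the temporal gauge. We continue it in time by the ordinary differential equation $\pt_th=-A_0h$. Here $A_0=P_>A_0$ is determined from the transformed fields $(A,E)$ by
\begin{equation}\label{A0}
\nabla A_0+\Pi^\perp[A,A_0]=-\Pi^\perp E=P_>\nabla\Delta^{-1}[A_j,E_j].
\end{equation}
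By \eqref{small} this is uniquely solvable while $\vn{A}_{H^{\sg_0}}<K_1+2$. The transformed fields satisfy
\begin{equation}\label{sys}
\pt_tA=E+\nabla A_0+[A,A_0],\qquad\pt_tE=\Delta A-\nabla\dv A+\mathcal N(A)-[A_0,E],
\end{equation}
where
\[
\mathcal N(A)=2[A_j,\pt_jA]-[A_j,\nabla A_j]+[\dv A,A]+[A_j,[A_j,A]].
\]
In particular the condition $\Pi^\perp A=0$ persists.

For each $m\ge3$ the map $h\mapsto A_0$ is locally Lipschitz on $H^m$. The tame product estimate in \eqref{A0} gives $\vn{A_0}_{H^m}\le C(1+\vn{A_0}_\infty)\vn{h}_{H^m}$, where $C$ depends on the smooth solution. So $h$ exists and is smooth as long as $\vn{A}_{H^{\sg_0}}$ stays away from $K_1+2$ and $A_0$ stays in $L^1_tL^\infty_x$. We show that both hold for a time $\tau(K_*)$.

{\bf Step 1.} (Fixed time bounds.) We have
\[
\pt_jw_k-\pt_kw_j=F_{jk}-[w_j,w_k],\qquad\dv w=\dv A-D\cdot a+[w_j,a_j],
\]
and $\dv A$ has frequency at most $\Lambda$. So $\vn{w}_{H^1}\ls1+\vn{w}_4^2$. Also $w=A-a$ is $O(1)$ in some $L^q$ with $q>3$. Interpolation with $L^6$ gives $\vn{w}_4^2\ls\vn{w}_{H^1}^\theta$ with $\theta<1$. Hence $\vn{w}_{H^1}\ls1$, and \eqref{reg} holds. Split $w=w^{df}+w^{cf}$ with $w^{df}=\bP w$. The formula for $\dv w$ and \eqref{dec1} give
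\begin{equation}\label{cf}
\vn{w^{cf}}_{L^\infty\cap W^{3/4,4}}\ls\vn{w^{cf}}_{W^{1,p}}\ls1 .
\end{equation}
By \eqref{A0}, \eqref{small} and \eqref{prod1}, $\vn{A_0}_{H^1}\ls1$. Thus $\vn{\pt_tA}_{H^{-1}}\ls1$. Interpolating with \eqref{reg}, we get $\vn{A}_{H^{\sg_0}}\le K_1+\frac32$ if $\tau$ is small.

{\bf Step 2.} (Bounds on $A_0$.) Let $\sg_0\le\sg<\sg'<s$ and $q=3/(1-\sg)$. We claim that
\begin{equation}\label{A0b}
\vn{A_0}_{H^{1+\sg}}\ls\vn{[A_j,E_j]}_{H^{\sg-1}}\ls1+\vn{w^{df}}_q .
\end{equation}
For $\sg=\sg_0$ the first inequality follows from \eqref{A0} and \eqref{small}. For larger $\sg$ use in addition that $H^{1+\sg_0}$ acts on $H^\sg$.

For the second inequality, the $L^2$ part of $E$ is handled by $L^q\times L^2\to H^{\sg-1}$. In $[A,\pt b]$ we use a Littlewood-Paley decomposition. If $b$ has much higher frequency than $A$, use $L^4\times W^{\sg'-1,4}$. The other terms are $[P_\lambda A,\pt P_{\ls\lambda}b]$, where $\vn{\pt P_{\ls\lambda}b}_4\ls\lambda^{1-\sg'}$. Here $a$ contributes $O_2(\lambda^{1-2\sg'})$. By Bernstein's inequality, $w$ contributes $O(\lambda^{-1/4})$ in $L^{2q/(q+2)}\subset H^{\sg-1}$. Both bounds are summable.

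{\bf Step 3.} (The wave equation for $w^{df}$.) In the new gauge, \eqref{weq} gives
\begin{align*}
\pt_tw^{df}-\bP\tilde E&=\bP([w,A_0]-r),\\
\pt_t\bP\tilde E-\Delta w^{df}&=\bP\big(\mathcal N(w)-[w,f]+J-[A_0,\tilde E]\big).
\end{align*}
Let $\mathcal S(t)$ be one plus the norm of the right side in $L^1([t_0,t];\cH^1)$. By Duhamel's formula and Minkowski's inequality, the estimates \eqref{Str} and \eqref{null} apply to $w^{df}$ with $\mathcal S$ in place of the norm of the data. Thus $[w^{df}_j,\pt_jw^{df}]$ and $\bP[w^{df}_j,\nabla w^{df}_j]$ are $O(\mathcal S^2)$ in $L^2_{t,x}$. By \eqref{cf}, \eqref{dec1} and H\"older's inequality, the other terms of $\mathcal N(w)$ and the term $[w,f]$ are $O_2(1)$. By \eqref{A0b}, the terms with $A_0$ are $O(\mathcal S)$ in $L^2_t\cH^1$. Hence $\mathcal S\ls1+\tau^{1/2}\mathcal S^2$. For small $\tau$, continuity gives
\begin{equation}\label{S}
\mathcal S\ls1,\qquad\vn{A_0}_{L^2_tH^{1+\sg}}\ls1\quad(\sg<s).
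\end{equation}
The gauge therefore exists on the whole interval. The same holds for $A'$.

\subsection{The difference estimate}
Let $\delta A=A-A'$, $\delta E=E-E'$, $\delta A_0=A_0-A_0'$ and
\[
y(t)=\vn{(\delta A,\Pi\delta E)(t)}_{\cH^{1/2}} .
\]

{\bf Step 1.} (The elliptic variables.) The constraint gives $\dv\delta E=-[\delta A_j,E_j]-[A'_j,\delta E_j]$. We estimate $P_>$ of the right side in $H^{-1}$. Use \eqref{prod1} for the first term, the dual of \eqref{prod2} for $[A',\Pi\delta E]$, and the dual of \eqref{small} to absorb $[A',\Pi^\perp\delta E]$. Next subtract the equations \eqref{A0}, and use \eqref{small} and $\vn{[\delta A,A_0]}_2\ls\vn{\delta A}_3\vn{A_0}_6$. This gives
\begin{equation}\label{ell}
\vn{\Pi^\perp\delta E}_2+\vn{\delta A_0}_{H^1}\ls y .
\end{equation}

{\bf Step 2.} (The linear estimate.) Applying $\Pi$ to \eqref{sys} gives
\begin{equation}\label{diff}
\begin{aligned}
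\pt_t\delta A-\Pi\delta E&=\Pi\big([\delta A,A_0]+[A',\delta A_0]\big),\\
\pt_t\Pi\delta E-\Delta\delta A&=-\nabla\dv\delta A+\Pi\big(\mathcal N(A)-\mathcal N(A')-[\delta A_0,E]-[A_0',\delta E]\big).
\end{aligned}
\end{equation}
Let $\mathcal T\psi=\sum_\lambda[P_{\ll\lambda}w'^{\,df}_j,\pt_jP_\lambda\psi]$ and
\[
\mathbf y=\vn{y}_{L^\infty_t}+\vn{\delta A}_{L^4_{t,x}}+\vn{\mathcal T\delta A}_{L^2_tH^{-1/2}} .
\]
For a free wave $\psi$, \eqref{null} and \eqref{S} give $\vn{\mathcal T\psi}_{L^2_tH^{-1/2}}\ls\vn{\psi[t_0]}_{\cH^{1/2}}$. Combine this with \eqref{Str}, its dual, and the Christ-Kiselev lemma \cite{CK}, which applies since $\frac43<2$. We conclude that $\mathbf y$ is controlled by $y(t_0)$ plus the norm of the right side of \eqref{diff} in
\[
L^1_tH^{1/2}\times\big(L^1_tH^{-1/2}+L^{4/3}_{t,x}\big).
\]

{\bf Step 3.} (The nonlinear terms.) We show that this norm is $\ls\tau^{1/2}\mathbf y$. For the terms with $A_0$ or $A_0'$ use \eqref{S}. For those with $\delta A_0$ use \eqref{ell}, \eqref{prod1} and \eqref{prod2}. For the cubic terms use $L^6\times L^6\times L^3\to L^{3/2}\subset H^{-1/2}$. Terms containing $\dv\delta A$ are harmless, because this factor has frequency at most $\Lambda$. So is $\Pi\nabla[A'_j,\delta A_j]$, and we may therefore replace $[A'_j,\nabla\delta A_j]$ by $-[\nabla A'_j,\delta A_j]$. There remain $[A'_j,\pt_j\delta A]$ and products of $\delta A$ with $\nabla A$ or $\nabla A'$.

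Write $A=w^{df}+z$ with $z=w^{cf}+a$, and likewise for $A'$. By \eqref{reg} and \eqref{cf}, $\vn{z}_{L^\infty\cap W^{\sg_0,4}}\ls1$. H\"older's inequality and the Coifman-Meyer paraproduct estimate give
\[
\big\||\delta A|\,(|\nabla w^{df}|+|\nabla w'^{\,df}|)\big\|_{4/3}+\big\|[w'^{\,df}_j,\pt_j\delta A]-\mathcal T\delta A\big\|_{4/3}\ls\vn{\delta A}_4 ,
\]
and $\mathcal T\delta A$ is controlled by $\mathbf y$. In the terms with $z$ or $z'$, let $\lambda$ be the frequency of that factor. There are three cases.
\begin{enumerate}
\item If $\delta A$ has frequency $\gg\lambda$, the sum of these terms is $O(\vn{z}_\infty\,y)$ in $H^{-1/2}$.
\item If $\delta A$ has frequency $\ll\lambda$, the term is $O(\lambda^{1/2-\sg_0}\vn{\delta A}_4)$ in $H^{-1/2}$, by $L^4\times L^4$.
\item If the frequencies are comparable, the term is $O(\lambda^{1/2-\sg_0}y)$ in $L^{4/3}$, by $L^4\times L^2$.
\end{enumerate}
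In each case H\"older's inequality in time gains at least $\tau^{1/2}$. For $\tau$ small we obtain $\mathbf y\ls y(t_0)$, which tends to zero by \eqref{start}. By \eqref{ell}, \eqref{reg} and interpolation, the two sequences are close in the new gauges. Also $\delta A_0\to0$ in $L^\infty_tH^1$.

\subsection{Return to the temporal gauge}
At time $t_0$ the transformations $h,h'$ are bounded in $H^{1+\sg}$ for all $\sg<s$, and $h-h'\to0$ in $L^2$. By $\pt_th=-A_0h$ and \eqref{S} they remain bounded in $H^{1+\sg}$. Moreover
\[
\vn{(h-h')(t)}_2\ls\vn{(h-h')(t_0)}_2+\vn{\delta A_0}_{L^1_tL^2}\to0 .
\]
So $h-h'\to0$ in $L^\infty_tH^{1+\sg}$ for all $\sg<s$. Applying $h^{-1}$ and $h'^{-1}$ shows that the original sequences are close on $[t_0,t_0+\tau]\cap[0,T]$. \qed

\end{document}
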